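# One-sided branching determines the transverse pseudo-Anosov flow; two-sided branching does not

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calegari proved that a taut foliation with one-sided branching of an atoroidal 3-manifold is transverse to a pseudo-Anosov flow. We prove that this is the only pseudo-Anosov flow almost transverse to the foliation, and that on a toroidal manifold there is none. We then show that uniqueness fails for two-sided branching, even when one of the flows has no perfect fits. This disproves a conjecture of Landry, Minsky and Taylor.

## 1. Introduction

Throughout, $M$ is a closed connected oriented 3-manifold and $G=\pi_1(M)$. *Atoroidal* means that $G$ contains no $\mathbb Z^2$. Let $\mathcal F$ be a co-oriented taut foliation, and let $L$ be the leaf space of its lift to $\widetilde M$, partially ordered by the co-orientation.

The foliation is *$\mathbb R$-covered* if $L\cong\mathbb R$. It has *one-sided branching* if it is not $\mathbb R$-covered and, for one of the two co-orientations, any two leaves have a common upper bound. We always use that co-orientation. In the remaining case it has *two-sided branching*.

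Pseudo-Anosov flows are understood in the topological sense and include Anosov flows. Transverse means positively transverse. A flow is *almost transverse* to $\mathcal F$ if some dynamic blow-up of it, possibly trivial, is transverse to $\mathcal F$ (see [LMT, §2]). Two flows are *equivalent* if a homeomorphism isotopic to the identity carries the oriented orbits of one to those of the other.

### Previous results

Suppose $M$ is atoroidal and $\mathcal F$ has one-sided branching. Calegari [C2] constructs a transverse pseudo-Anosov flow which is *regulating upward*: a lifted orbit that meets a leaf meets every higher leaf. He also shows that his construction is stable under deformations through foliations with one-sided branching. Fenley [F5] proved that this flow has no perfect fits. These results do not exclude other transverse flows.

Landry, Minsky and Taylor ask for a classification of the pseudo-Anosov flows almost transverse to a given foliation [LMT, Question 1.3], and propose the following.

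> **Conjecture** [LMT, Conjecture 1.4]. Let $\mathcal F$ be a taut foliation of an atoroidal 3-manifold which is not $\mathbb R$-covered. If $\mathcal F$ is almost transverse to a pseudo-Anosov flow $\varphi$ without perfect fits, then $\varphi$ is the only pseudo-Anosov flow almost transverse to $\mathcal F$.

The best results known to me are these.

* An $\mathbb R$-covered foliation of an atoroidal aspherical manifold has a transverse pseudo-Anosov flow [C1, F2], and has at most two [F6].
* Landry and Taylor [LT] proved the conjecture for finite depth foliations, extending the depth one results of [Hu] and [LMT]. This class does not include Calegari's foliations, which have no compact leaves.
* Gabai and Li [GL] proved that a closed hyperbolic 3-manifold carries only finitely many pseudo-Anosov flows.

### New results

**Theorem A.** *Let $\mathcal F$ be a taut foliation of $M$ with one-sided branching.*

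1. *$\mathcal F$ is almost transverse to a pseudo-Anosov flow if and only if $M$ is atoroidal.*
2. *Every such flow has no perfect fits, and its transverse blow-up is regulating upward.*
3. *Any two such flows are equivalent. In particular, each is equivalent to Calegari's flow.*
4. *If both flows are transverse to $\mathcal F$, the equivalence can be chosen to map every leaf of $\mathcal F$ to itself.*

The "if" in (1) is Calegari's theorem, and (2) was known for his particular flow. The rest is new. It answers the classification question, and proves the conjecture, for one-sided branching.

**Theorem B.** *Infinitely many closed hyperbolic rational homology spheres carry a minimal, co-oriented, taut $C^1$ foliation with two-sided branching that is transverse both to a singular pseudo-Anosov flow without perfect fits and to an Anosov flow.*

So the conjecture is false in general. We do not settle whether every taut foliation with two-sided branching of an atoroidal manifold has an almost transverse pseudo-Anosov flow.

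## 2. Results we use

Let $\psi$ be a pseudo-Anosov flow or a dynamic blow-up of one. The orbit space $\mathcal O$ of its lift to $\widetilde M$ is a plane. It has a $G$-equivariant compactification to a closed disc, whose boundary $\partial\mathcal O$ is unchanged by dynamic blow-up ([F5]; see [LMT, §2–3]).

**(R1)** If $\psi$ is transverse to $\mathcal F$, each $\lambda\in L$ projects homeomorphically onto an open set $U_\lambda\subset\mathcal O$, its *shadow*. The frontier of $U_\lambda$ is a disjoint union of properly embedded lines in stable and unstable leaves [F4, Theorem 4.1]. Each such line has two distinct endpoints in $\partial\mathcal O$.

**(R2)** A foliation transverse to an $\mathbb R$-covered Anosov flow is $\mathbb R$-covered. Any other pseudo-Anosov flow transverse to an $\mathbb R$-covered foliation is *regulating*: every lifted orbit meets every leaf [F3].

**(R3)** If a pseudo-Anosov flow is not an $\mathbb R$-covered Anosov flow, then $G$ acts minimally on $\partial\mathcal O$. On an atoroidal manifold, every pseudo-Anosov flow is transitive and has dense periodic orbits [BBM].

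**(R4)** A pseudo-Anosov flow has a perfect fit if and only if some closed orbit is freely homotopic to the inverse of a closed orbit, allowing multiples [F7, Theorem B]. If it has no perfect fits and is not a suspension Anosov flow, then $M$ is atoroidal [BM, Chapter 5].

**(R5)** Let $M$ be atoroidal and let $\psi$ be transverse to $\mathcal F$. Give the leaves hyperbolic metrics by Candel's theorem. There are degree one monotone maps $\pi_\lambda:\partial\mathcal O\to\partial\lambda$ which are $G$-equivariant and jointly continuous as a map into the bundle of ideal circles [LMT, Theorem 1.1 and §4]. Every ray of the stable or unstable foliation induced on $\lambda$ converges to a point of $\partial\lambda$ [F4, Corollary 5.5].

**(R6)** For two transitive pseudo-Anosov flows, a conjugacy between the actions of $G$ on the ideal circles extends to an equivariant homeomorphism of the orbit spaces preserving the pair of foliations [BFM, Theorem 1.5 and the discussion after it]. This is induced by an orbit equivalence homotopic to the identity. The equivalence preserves the direction of the flow if stable leaves go to stable leaves [Ba, BM].

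**(R7)** Let $M$ be atoroidal and let $\mathcal F$ have one-sided branching. Collapsing product pockets turns $\mathcal F$ into a minimal foliation with one-sided branching. In its leaf space $L_0$, any compact interval can be mapped into any open interval by an element of $G$ [C2, Theorem 2.2.7 and Corollary 2.3.3].

An atoroidal manifold carrying a pseudo-Anosov flow is hyperbolic by geometrization. Homotopic homeomorphisms of it are therefore isotopic [GMT].

## 3. Proof of Theorem A

In this section $\mathcal F$ has one-sided branching. By (R2), a flow almost transverse to $\mathcal F$ is not an $\mathbb R$-covered Anosov flow. By (R3), $G$ acts minimally on its ideal circle.

### 3.1. Parts (1) and (2)

**Lemma 1.** *Let $\psi$ be a dynamic blow-up of a pseudo-Anosov flow, transverse to $\mathcal F$. Then $\psi$ is regulating upward.*

*Proof.* Each leaf $\lambda$ separates $\widetilde M$. Let $A_\lambda$ and $B_\lambda$ be the sets of orbits lying entirely on its positive and negative side, respectively. These sets are closed, and
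$$\mathcal O=A_\lambda\sqcup U_\lambda\sqcup B_\lambda .$$
If $\lambda\le\nu$ then $B_\lambda\subset B_\nu$. It suffices to show that every $B_\lambda$ is empty.

Suppose $B_\lambda\ne\emptyset$. A boundary point of $B_\lambda$ lies on the frontier of $U_\lambda$, hence on a line as in (R1). This line bounds a closed half-plane disjoint from $U_\lambda$. The half-plane is connected, so it lies in $B_\lambda$. Thus there is an open arc $J\subset\partial\mathcal O$ such that $B_\lambda\cup J$ is a neighbourhood of $J$ in the closed disc.

By minimality, finitely many translates $g_1J,\dots,g_kJ$ cover $\partial\mathcal O$. Let $\nu$ be a common upper bound of the leaves $g_i\lambda$. Then $B_\nu$ contains every $g_iB_\lambda$, so $U_\nu$ has compact closure in $\mathcal O$. This contradicts (R1). ∎

Call $g\in G$ *positive* if $g\lambda>\lambda$ for all $\lambda$ above some leaf. Conjugates and positive powers of positive elements are positive. Since any two leaves have a common upper bound, $g$ and $g^{-1}$ cannot both be positive.

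By Lemma 1, an element translating a lifted orbit of $\psi$ forward is positive. Every closed orbit of the underlying pseudo-Anosov flow has a positive multiple freely homotopic to a closed orbit of $\psi$. Hence no two closed orbits have multiples freely homotopic to each other's inverses. By (R4), the flow has no perfect fits and $M$ is atoroidal. Together with the existence theorem of [C2] (see also [F5]), this proves (1) and (2).

### 3.2. The circle action is unique

From now on in this section, $M$ is atoroidal.

**Lemma 2.** *There is a constant $D$ such that any two comparable leaves contain points at distance at most $D$ in $\widetilde M$.*

*Proof.* Let $c:L\to L_0$ be the equivariant collapsing map of (R7). Fix a compact transversal in $\widetilde M$ whose image $J\subset L$ is not collapsed to a point, and let $D$ be its diameter. Given $\lambda<\nu$, some $g$ maps $c([\lambda,\nu])$ into the interior of $c(J)$. Then $g\lambda$ and $g\nu$ both meet the transversal. ∎

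**Proposition 3.** *Let $S$ and $S'$ be the ideal circles of two pseudo-Anosov flows almost transverse to $\mathcal F$. Then the actions of $G$ on $S$ and $S'$ are conjugate.*

*Proof.* We compare the circles through each leaf and then take a supremum, as in Ghys's construction of semiconjugacies [Gh].

Let $P\to\widetilde M$ be the unit tangent bundle of the lifted foliation. For $z\in\lambda$, identify the fibre $P_z$ with $\partial\lambda$ by geodesic rays. By (R5) we obtain continuous equivariant maps $\widetilde M\times S\to P$ and $\widetilde M\times S'\to P$.

Identify $S$ and $S'$ with $\mathbb R/\mathbb Z$. Since $\widetilde M$ is contractible, the universal cover $\widetilde P$ is a bundle of lines over $\widetilde M$. Our maps lift to continuous families of nondecreasing maps
$$p_z,\ p'_z:\mathbb R\to\widetilde P_z,$$
each sending a unit translation to a full turn. Define
$$h_z(x)=\max\{x' : p'_z(x')\le p_z(x)\}.$$
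Then $h_z$ is nondecreasing and $h_z(x+1)=h_z(x)+1$. It has three further properties.

*(a) $h_z$ depends only on the leaf through $z$.* For $z,z'\in\lambda$, the identification $P_z\cong\partial\lambda\cong P_{z'}$ lifts, by continuation along $\lambda$, to a map carrying $p_z$ to $p_{z'}$ and $p'_z$ to $p'_{z'}$.

*(b) Each $g\in G$ has lifts $\hat g,\hat g'$ of its two circle actions such that $h_{gz}\hat g=\hat g'h_z$ for all $z$.* Choose a lift $\tilde g$ of its action on $P$. By uniqueness of lifting, there are $\hat g,\hat g'$ with $p_{gz}\hat g=\tilde gp_z$ and $p'_{gz}\hat g'=\tilde gp'_z$ for all $z$. The claim follows.

*(c) For $z$ in a compact set, $|h_z(x)-x|$ is uniformly bounded.* Indeed, the angle from $p'_z(0)$ to $p_z(0)$ is continuous in $z$.

By (b), (c) and cocompactness, there is an integer $C$ such that $h_z\le h_{z'}+C$ whenever $d(z,z')\le D$. Any two leaves have a common upper bound. So (a) and Lemma 2 give
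$$h_z\le h_{z'}+2C\qquad\text{for all }z,z'\in\widetilde M .$$
Hence $h=\sup_z h_z$ is finite. It is nondecreasing, commutes with unit translation, and satisfies $h\hat g=\hat g'h$.

The points near which $h$ is not constant project to a nonempty closed invariant subset of $S$. By minimality, $h$ is strictly increasing. The image of $h$ projects to an invariant, hence dense, subset of $S'$, so $h$ has no jumps. Thus $h$ descends to a conjugacy. ∎

### 3.3. Parts (3) and (4)

By Proposition 3 and (R6), there is an equivariant homeomorphism $H:\mathcal O\to\mathcal O'$ between the orbit spaces of the two pseudo-Anosov flows, preserving the pair of foliations.

Let $g$ translate a periodic orbit $o\in\mathcal O$ forward. Then $g$ fixes $H(o)$. It translates $H(o)$ forward as well, since otherwise some power of $g$ and its inverse would both be positive. A forward element distinguishes the stable from the unstable leaf of its fixed point, expanding one and contracting the other. So $H$ takes stable leaves to stable leaves, and (R6) gives (3).

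Now suppose both flows are transverse to $\mathcal F$. With $o$ and $g$ as above, Lemma 1 gives a leaf $\nu$ meeting both $o$ and $H(o)$. Each of these orbits meets exactly the leaves in
$$\bigcup_{j\in\mathbb Z}[g^j\nu,g^{j+1}\nu].$$
Thus, for every $\lambda$, the open sets $H(U_\lambda)$ and $U'_\lambda$ contain the same periodic points. They therefore have the same closure. By (R1), a shadow is the interior of its closure. Hence $H(U_\lambda)=U'_\lambda$.

Sending a point to its orbit and its leaf identifies $\widetilde M$ with the open set $\{(o,\lambda):o\in U_\lambda\}\subset\mathcal O\times L$, and likewise for the second flow. So $(o,\lambda)\mapsto(H(o),\lambda)$ is an equivariant homeomorphism of $\widetilde M$. It preserves each leaf and carries oriented orbits to oriented orbits. This proves (4). ∎

## 4. Proof of Theorem B

We construct a Reeb field $R$ that collapses onto a pseudo-Anosov flow $\varphi$ without perfect fits. We then construct a vector field $X$, tangent to the contact planes, that turns strictly monotonically relative to the linearized flow of $R$. Such a field is Anosov, and its weak stable foliation is transverse to $R$. We arrange that along one closed orbit of $R$, the field $X$ has zero winding relative to the unstable direction. This prevents the foliation from being $\mathbb R$-covered.

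The construction uses Fried's surgery [Fr] and Hozoori's criterion for Anosov flows [Ho]. Blowing up pseudo-Anosov flows to Reeb flows appears in [Zu]. The function $\Theta$ below is modelled on the partial sections of [Fr] and [DS]. The picture of skew Anosov foliations in §4.6 is Thurston's [Th].

### 4.1. A monotone circle-valued function

Let $\Lambda=\{(u,v)\in\mathbb Z^2: u+v\equiv0 \bmod 4\}$. The map
$$f(u,v)=(v,\,6v-u)$$
is an area-preserving automorphism of $\mathbb R^2/\Lambda$. Its eigenvalues are $e^{\pm\kappa}=3\pm2\sqrt2$, with eigenvectors $(1,e^{\pm\kappa})$. It fixes
$$p=(0,0),\qquad q=(1,1),\qquad d=(\tfrac12,-\tfrac12).$$

Let $\Sigma$ be the compact surface obtained by replacing $p$ and $q$ by their circles of directions. Let
$$N=\Sigma\times[0,1]\big/\,(z,1)\sim(fz,0),$$
with suspension field $R=\partial_t$. Let $\delta$ be the closed orbit through $d$.

The torus is tiled by four unit squares $Q_j$, indexed by $j=\lfloor u\rfloor+\lfloor v\rfloor \bmod 4$. Let $\epsilon$ be the odd 4-periodic function equal to $1$ on $(0,2)$.

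The points $p,q$ cut the circle $\{u\in\mathbb Z\}$ into two arcs, on each of which $\epsilon(u+v)$ is constant. Define a continuous map $\theta:\Sigma\to\mathbb R/\mathbb Z$ that vanishes outside thin product neighbourhoods of these arcs. Across each arc, in the direction of increasing $u$, let it change monotonically by $-\epsilon(u+v)$.

Across $\{v\in\mathbb Z\}$, in the direction of increasing $v$, the map $\theta\circ f$ then changes by $-\epsilon(7v-u)=\epsilon(u+v)$. So $\theta\circ f-\theta$ changes by $\epsilon(j+\frac32)$ across each edge from $Q_j$ to $Q_{j+1}$. It therefore has a continuous real lift $w$ which, away from the edges, takes the values
$$1,\ 2,\ 1,\ 0\qquad\text{on}\qquad Q_0,\ Q_1,\ Q_2,\ Q_3 .$$

Take the neighbourhoods thin enough that they meet their $f$-preimages only in small boxes around the two vertices other than $p$ and $q$. For any real lift $\tilde\theta(z)$ of $\theta(z)$, the integer $\lfloor\tilde\theta(z)+w(z)\rfloor-\lceil\tilde\theta(z)\rceil$ is then the value assigned to one of the squares at or adjacent to $z$. So it is nonnegative.

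Define $\Theta:N\to\mathbb R/\mathbb Z$ by $\Theta(z,t)=\theta(z)+t\,w(z)$, and let $\omega\in H^1(N;\mathbb Z)$ be its class. We have the following properties.

* **(Θ1)** Along every orbit segment, a real lift of $\Theta$ is nondecreasing. On a segment of duration at least $2$ it takes an integer value. This follows from the preceding paragraph.
* **(Θ2)** $\Theta=0$ on $\delta$, since $d$ is the centre of $Q_3$.
* **(Θ3)** On either boundary torus, let $\ell$ be the class of a closed orbit and $m$ the class of the boundary circle of $\Sigma$. Then $\omega(\ell)=1$. The number $a=\omega(m)$ is $2$ on one torus and $-2$ on the other.

For (Θ3), the eigendirections at $p$ and $q$ point into $Q_0$ and $Q_2$, where $w=1$. A small circle around $p$ crosses the two arcs in opposite $u$-directions, so their contributions to $\omega(m)$ add. The two classes $m$, both oriented counterclockwise, sum to zero in homology.

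### 4.2. The manifolds and their Reeb fields

Choose eigencoordinates with $f(x,y)=(e^\kappa x,e^{-\kappa}y)$, and put $\Omega=dx\wedge dy$. Near each boundary torus define coordinates $(I,\vartheta,t)$ by
$$(e^{\kappa t}x,\ e^{-\kappa t}y)=\sqrt{2I}\,(\cos\vartheta,\sin\vartheta).$$
We use these as smooth coordinates up to the boundary $I=0$. With $h=\kappa I\sin2\vartheta$, they give
$$\Omega=d(I\,d\vartheta+h\,dt),\qquad R=\partial_t+h_\vartheta\,\partial_I-h_I\,\partial_\vartheta. \tag{1}$$

Attach an end $\{I\le0\}$ to each boundary torus. Extend (1) by setting $h=\kappa\rho(I)\sin2\vartheta$, where $\rho$ is smooth, $\rho(I)=I$ for $I\ge-\frac12$, and $\rho(I)=0$ for $I\le-1$. The field $R$ still spans $\ker\Omega$. The tori $I=0$ and $I=-1$ are invariant. So is the set $\sin 2\vartheta=0$. Consequently:

$$\text{in the attached ends, }\vartheta\text{ changes by at most }\pi/2\text{ along any orbit.}\tag{2}$$

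Fix a large integer $n$. How large is specified in §4.3. On each boundary torus put
$$\mu=(n+1)\,m+\bigl(1-(n+1)a\bigr)\,\ell .$$
Then $\omega(\mu)=1$, so $\mu$ is primitive. Let $M=M_n$ be the Dehn filling of $N$ along these two slopes, and let $V$ be the union of the two filling solid tori.

The Wang sequence gives $b_1(N)=2$ and $b_2(N)=1$. The classes $([dt],\omega)$ take the independent values $(1\mp2(n+1),1)$ on the two slopes. So $M_n$ is a rational homology sphere. Moreover $[dt]-\omega$ induces a homomorphism $H_1(M_n)\to\mathbb Z/(2n+2)$ sending $m$ to $\mp2$. Hence $|H_1(M_n)|\ge n+1$, and infinitely many of the $M_n$ are distinct.

**Lemma 4.** *$M$ can be obtained by truncating each end at a level $I_*<-1$ and collapsing the linear $\mu$-circles at that level, so that $R$ and $\Omega$ are smooth and nowhere zero on $M$, and $\Omega=d\alpha$ for a 1-form $\alpha$ with $\alpha(R)>0$.*

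*Proof.* A boundary torus generates $H_2(N;\mathbb R)$, and $\Omega$ vanishes on it. So $\Omega$ has a primitive $\alpha_0$ on the extended manifold. After subtracting an exact form, $\alpha_0-I\,d\vartheta$ is a constant combination of $d\vartheta$ and $dt$ on each component of $\{I\le-1\}$.

Choose a closed form $\zeta$ in the class $[dt]+C'\omega$, also with constant coefficients there. Take $C'>0$ so large that $\int_\mu\zeta>0$ in both ends.

Let $N'$ be the compact invariant set consisting of $N$ and the collars $-1\le I\le0$. By (Θ1), (Θ3) and (2), the integral of $\zeta$ over an orbit segment in $N'$ of duration $T$ is at least $T-O(1)$. Put $\alpha_1=\alpha_0+C\zeta$. For large $C$, the form $\alpha_1$ has positive integral over all sufficiently long orbit segments in $N'$, and over $\mu$ at level $I=-1$.

On $\{I\le-1\}$ we then have $\int_\mu\alpha_1=2\pi(n+1)(I-I_*)$ for some $I_*<-1$, depending on the end. Choose linear angle coordinates $(\eta,z)$ on the torus for which $\mu$ is the $\eta$-circle. Then $d\vartheta=(n+1)\,d\eta+k\,dz$ for a constant $k$. With $r^2=I-I_*$,
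$$\alpha_1=r^2\bigl((n+1)\,d\eta+k\,dz\bigr)+c\,dz$$
for a constant $c$.

Regard $(r,\eta)$ as polar coordinates on a disc. Then $\alpha_1$ extends smoothly over the core, and $d\alpha_1$ is positive on the meridian discs. The field $R$ is a constant combination of $\partial_\eta$ and $\partial_z$, so it extends too. Here $\alpha_1(R)$ is constant, and it is positive because it is positive at $I=-1$.

Finally, write $R_s$ for the flow and put $\alpha=\frac1T\int_0^TR_s^*\alpha_1\,ds$ with $T$ large. Then $\alpha(R)>0$. Since the flow preserves $\Omega$, we have $d\alpha=\Omega$. ∎

Thus $\alpha$ is a contact form, and $R$ is a positive multiple of its Reeb field. Both $N$ and $V$ are invariant.

### 4.3. A turning direction field

Let $E=TM/\langle R\rangle$, oriented by $\Omega$. Give it a metric whose restriction to $N'$ does not depend on $n$. A *direction field* is a section of its circle bundle of rays.

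Given a direction field $\sigma$, measure angles **clockwise** from $\sigma$. The linearized flow lifts to a flow
$$(x,b)\mapsto\bigl(R_sx,\ \Gamma_s(x,b)\bigr)$$
on $M\times\mathbb R$, where $\Gamma_s$ is increasing in $b$ and commutes with $b\mapsto b+2\pi$. Call $\Gamma_T(x,0)$ the *gain* of $\sigma$ along the orbit segment of duration $T$ starting at $x$.

**Lemma 5.** *For large $n$, there are a continuous direction field $\sigma$ on $M$ and a time $T>0$ such that $\sigma$ has positive gain along every segment of duration $T$. Along $\delta$, the field $\sigma$ is nowhere tangent to the unstable direction.*

*Proof.* On the interior of $N$, let $\sigma_\flat$ be the direction of $e^{-\kappa t}\partial_x+e^{\kappa t}\partial_y$. This is compatible with the gluing by $f$. It turns strictly counterclockwise in the flow-invariant frame $(\partial_x,\partial_y)$, so it has positive gain on every segment. Near the boundary it is the direction of
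$$2I\cos(\tfrac\pi4-\vartheta)\,\partial_I+\sin(\tfrac\pi4-\vartheta)\,\partial_\vartheta. \tag{3}$$

By (Θ3) and (2), there is $T_0\ge2$ such that $\Theta$ increases by at least $1$ along every segment of duration $T_0$ in $\partial N$. Choose a thin collar $W$ of $\partial N$ in $N$, disjoint from $\delta$, such that $\Theta$ increases by at least $\frac12$ along every segment of duration $T_0$ with an endpoint in $W$.

In (3), replace $2I$ by a strictly positive continuous function that agrees with $2I$ outside $W$. This gives a direction field $\sigma_0$ on all of $N$. On the interior it is homotopic to $\sigma_\flat$ by a homotopy supported in $W$. None of these choices depends on $n$.

Define $\sigma$ on $N$ by rotating $\sigma_0$ counterclockwise through $2\pi n\Theta$. By (Θ2), $\sigma=\sigma_\flat$ along $\delta$, which gives the last assertion.

*Gain on $N$.* Consider a segment of duration $T_0$. If it has an endpoint in $W$, its gain is at least $\pi n-C_1$, with $C_1$ independent of $n$. This is positive for large $n$.

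If neither endpoint is in $W$, the gain of $\sigma_0$ equals that of $\sigma_\flat$ and is positive. By (Θ1), we can lift $\Theta$ along the segment so that it is $\le0$ at the start and $\ge0$ at the end. Passing from $\sigma_0$ to $\sigma$ therefore moves the initial direction clockwise and the final reference direction counterclockwise. Neither change decreases the gain.

So the gain is positive on all segments in $N$ of duration $T_0$. By monotonicity of $\Gamma$, the same holds for every positive integer multiple of $T_0$.

*Extension over $V$.* On a boundary torus, the counterclockwise angle from $\partial_I$ to $\sigma$ is homotopic to
$$n(2\pi t+a\vartheta)-\vartheta. \tag{4}$$
Its degree on $\mu$ is $n\,\omega(\mu)-(n+1)=-1$. The radial direction $\partial_I$ has degree $+1$ on $\mu$ in a trivialization of $E$ over the solid torus. So $\sigma$ has degree $0$ there and extends continuously over $V$.

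*Gain on $V$.* Off the cores, the angle from $\partial_I$ to $\sigma$ differs from (4) by a bounded real function. By (2), it increases by $2\pi nT+O(1)$ in time $T$. The linearized flow preserves $\partial_I$ where $I\le-1$. On the collars $-1\le I\le0$, it turns directions relative to $\partial_I$ at a rate bounded by a constant $C_2$ independent of $n$.

The gain is therefore at least $(2\pi n-C_2)T-O(1)$, with error independent of the segment. By continuity this also holds on the cores. Take $2\pi n>C_2$, and then take $T$ to be a large multiple of $T_0$. ∎

**Lemma 6.** *The field $\sigma$ is homotopic to a smooth direction field $\bar\sigma$ that turns counterclockwise with strictly positive speed relative to the linearized flow.*

*Proof.* Positive gain in time $T$ is an open condition, so we may assume $\sigma$ is smooth. For $K>0$ put
$$\Psi(x,b)=\int_0^Te^{-s}\exp\bigl(K\,\Gamma_s(x,b)\bigr)\,ds .$$
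Then $\partial_b\Psi>0$, and $\Psi(x,\cdot)$ maps $\mathbb R$ onto $(0,\infty)$.

For $s$ near $T$, the function $\Gamma_s(x,0)$ has a uniform positive lower bound. So for large $K$ we have $\Psi(x,0)>1$ for all $x$. The level set $\{\Psi=1\}$ is then the graph of a smooth negative function. Let $\bar\sigma$ be the corresponding direction field.

The derivative of $\Psi$ along the lifted flow is
$$\Psi+e^{-T}e^{K\Gamma_T(x,b)}-e^{Kb}.$$
This is positive on the graph, where $\Psi=1$ and $b<0$. So transported directions cross $\bar\sigma$ transversally and clockwise, as required. ∎

### 4.4. The foliation and a transverse Anosov flow

Let $X$ be a smooth nonvanishing section of $\ker\alpha$ representing $\bar\sigma$, and put $\beta=\iota_X\Omega$. Then $\beta(R)=0$ and $X$ spans $\ker\alpha\cap\ker\beta$.

Take flow-box coordinates with $R=\partial_t$ and $\Omega=dx\wedge dy$. Modulo $R$, write $X=\varrho(\cos\gamma\,\partial_x+\sin\gamma\,\partial_y)$. Lemma 6 says that $\partial_t\gamma>0$. We compute
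$$\alpha\wedge d\alpha=\alpha(R)\,dt\wedge dx\wedge dy,\qquad \beta\wedge d\beta=-\varrho^2\,\partial_t\gamma\;dt\wedge dx\wedge dy .$$
So $\alpha$ and $\beta$ are contact forms of opposite signs with transverse kernels, and the Reeb field of $\alpha$ lies in $\ker\beta$. Hozoori's criterion [Ho] states that under these conditions, a vector field spanning $\ker\alpha\cap\ker\beta$ is Anosov.

Let $\mathcal F$ be the weak stable foliation of $X$. It is of class $C^1$, as for any smooth Anosov flow in dimension three.

We claim that $R$ is transverse to $\mathcal F$. We have $\mathcal L_X\alpha=\beta$ and $\mathcal L_X\beta=k_1\alpha+k_2\beta$ for functions $k_1,k_2$. Since
$$\iota_X(\alpha\wedge d\alpha)=-\alpha\wedge\beta,\qquad \iota_X(\beta\wedge d\beta)=k_1\,\alpha\wedge\beta,$$
we get $k_1>0$. For a vector $Y$ transported by the flow of $X$, the functions $A=\alpha(Y)$ and $B=\beta(Y)$ satisfy
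$$\dot A=B,\qquad \dot B=k_1A+k_2B .$$
If initially $Y=R$, then $A>0$ and $B=0$. Hence $B>0$ at all later times, and $A$ increases. But $A\to0$ for vectors tangent to $\mathcal F$. This proves the claim.

Co-orient $\mathcal F$ by $R$. For small $\varepsilon>0$, the field $X+\varepsilon R$ is Anosov by structural stability, and it is transverse to $\mathcal F$.

### 4.5. A transverse flow without perfect fits

**Lemma 7.** *$\mathcal F$ restricts to a fibration by meridian discs on each component $V_0$ of $V$.*

*Proof.* The field $R$ is tangent to $\partial V_0$ and transverse to $\mathcal F$. So $\mathcal F$ is transverse to $\partial V_0$, and doubling gives a co-oriented foliation of $S^2\times S^1$.

The Reeb flow preserves $V_0$ and a volume form. By recurrence, every interior point of $V_0$ lies on a closed transversal in $V_0$. Hence the double has no separating compact leaf, and in particular no Reeb component. By Novikov's theorem and Reeb stability, the double is fibred by spheres. No such sphere lies inside $V_0$, since it would separate. So each leaf of $\mathcal F|_{V_0}$ doubles to a sphere and is a disc. ∎

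A neighbourhood of $V_0$ therefore has $C^1$ coordinates $D^2(2)\times S^1$ in which $V_0=D^2(1)\times S^1$ and the leaves are the discs. Reparametrize $R$ so that it has unit speed in the $S^1$ coordinate near $V_0$. Collapse each disc $D^2(1)\times\{z\}$ to its centre, by a radial map that is a homeomorphism on the complement and the identity near radius $2$.

Doing this for both components gives a map $M\to M$ preserving every leaf of $\mathcal F$. The flow of $R$ descends to a flow $\varphi$ transverse to $\mathcal F$.

The flow $\varphi$ is obtained from the suspension flow on $N$ by collapsing fibrations of the boundary tori by transverse circles of slope $\mu$. This is Fried's surgery [Fr], so $\varphi$ is a transitive pseudo-Anosov flow. Each boundary torus carries the traces of two stable prongs, and $|\mu\cdot\ell|=n+1$. So $\varphi$ has two singular orbits, each with $2(n+1)$ prongs. In particular it is not orbit equivalent to an Anosov flow.

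**Lemma 8.** *$\varphi$ has no perfect fits.*

*Proof.* A perfect fit gives a proper embedding of $[0,1]^2\setminus\{(1,1)\}$ in the orbit space $\mathcal O$, taking the two product foliations to the stable and unstable foliations. After shrinking, it contains no singular point.

It then lifts to the universal cover of the complement of the singular points. This cover is the orbit space of the suspension flow on the universal cover of $\operatorname{int}N$, that is, the universal cover of the punctured torus. In the coordinates $(x,y)$, the lift is a Euclidean rectangle with one corner removed. The rectangle is bounded, because two adjacent sides are compact.

The missing corner is either an ordinary point or a puncture. Accordingly, the two sides approaching it converge in $\mathcal O$ to a regular or a singular point. Both cases contradict properness. ∎

By (R4), $M$ is atoroidal, hence hyperbolic. By (R3), $X$ is transitive, so $\mathcal F$ is minimal and taut.

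### 4.6. The foliation is not $\mathbb R$-covered

Suppose that $L\cong\mathbb R$. Since $M$ is hyperbolic, $X$ is a skew $\mathbb R$-covered Anosov flow. We use the following standard facts [Ba, F1, Th].

* There is a homeomorphism $\tau:L\to L$ commuting with $G$, with $\tau\lambda>\lambda$. The lifted weak unstable leaves can be indexed as $u_s$, $s\in L$, so that $u_s$ meets $\lambda$ exactly when $s<\lambda<\tau s$. The intersection is then a single orbit.
* The $X$-orbits in a leaf $\lambda$ are uniform quasigeodesics with a common forward endpoint $e(\lambda)\in\partial\lambda$. Their backward endpoints parametrize $\partial\lambda\setminus\{e(\lambda)\}$ homeomorphically.

**A common compactification.** Since $\varphi$ is singular, it is regulating by (R2). So every leaf projects homeomorphically onto its orbit space $\mathcal O$.

The $\varphi$-time from a point of a leaf $\lambda$ to $\tau\lambda$ is a continuous $G$-invariant function on $\widetilde M$, hence bounded. By compactness of $M$, the flow maps $\lambda\to\lambda'$ for $\lambda\le\lambda'\le\tau\lambda$, and their inverses, are uniformly equicontinuous. They are therefore uniform quasi-isometries. So the hyperbolic compactifications of all the leaves define one compactification of $\mathcal O$ to a closed disc $\Delta$, on which $G$ acts.

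**The map $e:L\to\partial\Delta$ is a covering.** The orbits in $u_s$ are backward asymptotic, so their backward endpoints define a single point $\xi(s)\in\partial\Delta$. For every $\lambda$, the map $\xi$ sends $(\tau^{-1}\lambda,\lambda)$ homeomorphically onto $\partial\Delta\setminus\{e(\lambda)\}$. So $\xi$ is a local homeomorphism. By continuity,
$$\xi(\tau^{-1}\lambda)=\xi(\lambda)=e(\lambda).$$
Hence $e=\xi$ is a universal covering of $\partial\Delta$.

**The closed orbit $\delta$.** Let $o\in\mathcal O$ be a lift of $\delta$, and let $g$ be the corresponding deck transformation. The orbit $o$ crosses each leaf exactly once and is translated by $g$. So $g$ has no fixed point in $L$.

Since $f$ has positive eigenvalues, $g$ preserves an unstable half-leaf $r$ at $o$. By (R5), $r$ converges to a point of $\partial\Delta$.

For $\lambda\in L$, project the forward $X$-orbit of the point $o\cap\lambda$ to $\mathcal O$. This gives an arc $c_\lambda\subset\Delta$ from $o$ to $e(\lambda)$, and $c_{g\lambda}=g\,c_\lambda$. These arcs vary continuously on compact sets and are quasigeodesics with locally uniform constants. So they vary continuously in $\Delta$.

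The flow is smooth near $\delta$, so we may replace $o$ by its circle of directions to obtain a closed annulus. Pass to its universal cover, a strip. Let $\tilde g$ be the lift of $g$ that preserves a lift of $r$. It has a fixed point on the outer boundary line. Lift the arcs to a continuous family $\tilde c_\lambda$.

The arcs $\tilde c_{g\lambda}$ and $\tilde g\,\tilde c_\lambda$ differ by a whole number of turns. Comparing their initial directions shows that this number is the winding of $X$ along $\delta$ relative to the unstable direction. By Lemmas 5 and 6 it is zero. Hence
$$\tilde c_{g\lambda}=\tilde g\,\tilde c_\lambda .$$

Taking outer endpoints gives a lift $\tilde e$ of $e$ with $\tilde e\circ g=\tilde g\circ\tilde e$. Since $e$ is a universal covering, $\tilde e$ is a homeomorphism from $L$ onto the outer boundary line. It conjugates $g$, which has no fixed point, to $\tilde g$, which has one. This is a contradiction.

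Thus $\mathcal F$ is not $\mathbb R$-covered. It is transverse to the singular flow $\varphi$, which has no perfect fits, and to the Anosov flow of $X+\varepsilon R$. By Theorem A it cannot have one-sided branching, so it has two-sided branching. This proves Theorem B. ∎
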